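\documentclass[a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Cu}{\mathcal C}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

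\title[A discrete-or-dense alternative]{A discrete-or-dense alternative for mapping class groups acting on compact character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The pure mapping class group of a sphere with $n$ punctures acts on each Deroin--Tholozan relative character variety, a copy of $\CP^{n-3}$. We prove that, for $n\geq 7$ and all peripheral angles, it is either discrete or $C^\infty$-dense in the group of all Hamiltonian diffeomorphisms. We show that it is dense when $n$ is large and the scaling factor stays away from its upper bound $2\pi$. Every Hamiltonian diffeomorphism of $\CP^{n-3}$ is then a limit of pseudo-Anosov mapping classes. We also obtain versions of the alternative for $n=5,6$ and for $\SU(2)$ character varieties of punctured surfaces.
\end{abstract}

\maketitle

\section{Introduction}

The pure mapping class group $\Gamma$ of a punctured surface acts on its relative character varieties and preserves the Goldman symplectic form. On compact components, Dehn twists are integrable maps, while the group they generate acts chaotically.

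Deroin and Tholozan \cite{DT} found such components for representations of the $n$ times punctured sphere into $\PSL(2,\R)$. There is one for each vector of peripheral rotation angles $\alpha\in(0,2\pi)^n$ whose \emph{scaling factor}
\[
\lambda=\alpha_1+\dots+\alpha_n-2\pi(n-1)<2\pi
\]
is positive. This \emph{Deroin--Tholozan component} $M$ is symplectomorphic to $\CP^{n-3}$, and Maret \cite{Mar} equipped it with action-angle coordinates using chains of hyperbolic triangles. The individual orbits of $\Gamma$ are now well understood, largely through these coordinates. The action is ergodic \cite{MarE}, infinite orbits are dense \cite{BFM}, and invariant measures are classified \cite{BoM}. There are finitely many finite orbits for $n=5,6$ and none for $n\geq7$ \cite{BrM}.

These results describe how $\Gamma$ moves one point. We study how it moves all points at once. The group $\Gamma$ embeds in the group $\Ham(M)$ of Hamiltonian diffeomorphisms, and we ask for its closure.

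\subsection{The results}
Groups of diffeomorphisms carry the $C^\infty$ topology. Our main result holds for all peripheral angles.

\begin{thmx}\label{A}
Let $M$ be a Deroin--Tholozan component with $n\geq5$. Either $\Gamma$ is discrete, or its closure contains the flow of every Hamiltonian of zero mean that vanishes near the finite orbits. In particular, if $n\geq7$, then $\Gamma$ is either discrete or dense in $\Ham(M)$.
\end{thmx}

With many punctures, density holds on nearly the whole range of $\lambda$.

\begin{thmx}\label{B}
For every $\lambda_0<2\pi$ there is $n_0$ such that $\Gamma$ is dense in $\Ham(M)$ for every Deroin--Tholozan component with $n\geq n_0$ and $\lambda\leq\lambda_0$. For each $n\geq7$, it is dense for a nonempty open set of $\alpha$.
\end{thmx}

Thus every behaviour that occurs on an open subset of $\Ham(\CP^{n-3})$ occurs for a mapping class. One can say more.

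\begin{corx}\label{Cor}
On the components of Theorem~\ref{B}, every nontrivial normal subgroup of $\Gamma$ is dense in $\Ham(M)$, and so is the set of pseudo-Anosov classes. For every $\eps>0$, some pseudo-Anosov class acts with topological entropy less than $\eps$, and some pseudo-Anosov class has invariant Lagrangian tori filling a proportion at least $1-\eps$ of the volume.
\end{corx}

The alternative also holds in what we call the \emph{unitary case}. Here the surface has genus $g=0$ and $n\geq5$ punctures, or genus $g\geq2$ and $n\geq1$ punctures. The peripheral traces lie in $(-2,2)$ and at most one of them is zero. The relative $\SU(2)$ character variety $M$ is assumed to be nonempty and to contain no reducible representation. Multiplication by sign characters of the closed surface of genus $g$ defines a finite group $A$ of symplectomorphisms of $M$, normalized by $\Gamma$. Any flow in the closure of $\Gamma$ commutes with $A$.

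\begin{thmx}\label{D}
In the unitary case, either $\Gamma$ is discrete, or there is an open set $\Omega\subset M$ of full measure, containing all dense orbits, with the following property. The closure of $\Gamma$ contains the flow of every $A$-invariant Hamiltonian with compact support in $\Omega$ and zero mean on each component of $\Omega$.
\end{thmx}

Both possibilities in Theorem~\ref{D} occur. For one traceless puncture, Daemi and Scaduto \cite{DS} proved that $\Gamma$ injects into the symplectic mapping class group of $M$, so it is discrete. If three peripheral classes are close to the identity, it is not (Section~\ref{sec:end}). We do not know whether $\Gamma$ is discrete on some Deroin--Tholozan component with $n\geq5$, and we do not treat $n=4$.

The proofs build on several earlier ideas. The relation between Dehn twists and Hamiltonian flows is Goldman's \cite{G86,G97}. Ghys \cite{Gh} used iterated commutators to produce diffeomorphisms converging to the identity. Rebelo and Roeder \cite{RR} applied this to find open subsets of complex cubic surfaces, including character varieties of the four-punctured sphere, on which the action is not discrete. Constructions of vector fields in the closure of a group, such as that of Loray and Rebelo \cite{LR}, renormalize by a contraction, and a symplectic group contains none. Berger and Turaev \cite{BT} and Daemi and Scaduto \cite{DS} approximate Hamiltonian diffeomorphisms by products of shears and by holonomy perturbations, respectively. Those generators depend on arbitrary functions, whereas $\Gamma$ is finitely generated. Theorem~\ref{B} can be seen as a classical counterpart of the density of Jones representations \cite{FLW}.

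We replace the contraction by Fourier analysis. A mapping class close to the identity is nearly a short flow of some Hamiltonian $h$, about which we know very little. Linear combinations of the images of $h$ under powers of a Dehn twist isolate thin layers between level sets of an action coordinate. Poisson brackets intersect these layers and yield all Hamiltonians of zero mean supported in one tiny ball. An induction on scales, reminiscent of the Solovay--Kitaev algorithm, then reaches a ball of fixed size.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects facts on traces and twists. Section~\ref{sec:web} shows that the level sets of traces have no unexpected symmetry, and makes this quantitative. Section~\ref{sec:calc} sets up a calculus for mapping classes near the identity. Theorems~\ref{A} and~\ref{D} are proved in Section~\ref{sec:alt}. Theorem~\ref{B} and Corollary~\ref{Cor} are proved in Section~\ref{sec:B}.

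\section{Preliminaries}\label{sec:prelim}

Throughout, $M$ is as in Theorem~\ref{A} or Theorem~\ref{D}, and $A$ is trivial in genus zero. It is a closed connected analytic symplectic manifold of dimension $D=6g-6+2n$ with $H^1(M;\R)=0$. In the unitary case this holds because $M$ is a smooth rational projective variety \cite{MS,BY}. The action of $\Gamma$ is ergodic \cite{G97,MarE}. We write $X_f$ for the Hamiltonian vector field of $f$, and take divergences with respect to the symplectic volume.

\subsection{Chains of triangles}\label{sec:chains}
Let $\phi$ be a Deroin--Tholozan representation and let $c_1,\dots,c_n$ be peripheral generators with product $1$. Then $\phi(c_i)$ is a clockwise rotation of angle $\theta_i=2\pi-\alpha_i$ around a point $C_i$, and $\sum\theta_i=2\pi-\lambda$. The product $\phi(c_1\cdots c_{i+1})$ is a clockwise rotation of some angle $\beta_i\in(0,2\pi)$ around a point $B_i$. By \cite[Section 3]{Mar}, the triangle $B_iC_{i+2}B_{i+1}$ has interior angles $\beta_i/2$, $\theta_{i+2}/2$, $\pi-\beta_{i+1}/2$, or else it is a point and $\beta_{i+1}=\beta_i+\theta_{i+2}$. Moreover,
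\begin{equation}\label{eq:range}
\beta_i\leq\lambda+\theta_1+\dots+\theta_{i+1}.
\end{equation}

We lift these representations to $\SL(2,\R)$ with fixed peripheral traces. At most one of these traces vanishes, since $\sum\theta_i<2\pi$. The character determines the point of $M$, because reversing the orientation of the plane changes $\alpha$.

\subsection{Traces and twists}
By a \emph{curve} we mean an isotopy class of essential, non-peripheral, simple closed curves. Each curve $c$ has an analytic trace function $T_c\colon M\to[-2,2]$. These functions generate the coordinate ring of the complex relative character variety. Write $T_c=2\cos(\beta_c/2)$ with $\beta_c\in[0,2\pi]$. The function $\beta_c$ is subanalytic and $1/2$-H\"older.

On $M_c=\{|T_c|<2\}$, a constant multiple of $X_{\beta_c}$ generates Goldman's $2\pi$-periodic twist flow $\Phi_c^\theta$, and
\begin{equation}\label{eq:twist}
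\tau_c(x)=\Phi_c^{\beta_c(x)}(x).
\end{equation}
Here $\tau_c\in\Gamma$ is a Dehn twist along $c$ if $c$ separates, and the square of one otherwise \cite{G97,DT}. It commutes with $A$. On a Deroin--Tholozan component $M_c=M$, so $\tau_c$ is generated by a multiple of $\beta_c^2$ and $\Gamma$ acts by Hamiltonian diffeomorphisms.

The derivatives of $\theta\mapsto\Phi_c^\theta(x)$ are bounded uniformly in $x\in M_c$, and the $C^r$ norm of $\tau_c^j$ is $O(1+|j|^r)$. This is clear if $M_c=M$. In the unitary case, both maps multiply the images of generators by elements $\exp(\theta\xi)$ with $\xi$ bounded, or by powers of $\phi(c)$, and the bounds follow.

\begin{lem}\label{lem:indep}
The products $T_{c_1}\cdots T_{c_k}$, taken over all multisets of pairwise disjoint curves, are linearly independent on $M$. Consequently:
\begin{enumerate}
\item the traces of distinct disjoint curves are algebraically independent;
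\item $\{T_a,T_b\}\not\equiv0$ whenever $a$ and $b$ intersect;
\item $\Gamma$ acts faithfully.
\end{enumerate}
\end{lem}
\begin{proof}
The complex relative character variety is irreducible of dimension $D$, and these products form a basis of its coordinate ring \cite[Section 1.1]{FKL}. The manifold $M$ is a $D$-dimensional set of real points, so it is Zariski dense. This gives the first assertion and (1). If $\{T_a,T_b\}\equiv0$, then $T_b\circ\tau_a=T_b$ by \eqref{eq:twist}. Hence $\tau_a$ fixes $b$, and $a$ and $b$ are disjoint. An element acting trivially fixes all curves, and is therefore trivial on the surfaces under consideration.
\end{proof}

\section{The web of traces}\label{sec:web}

\subsection{Rigidity property}

\begin{prop}\label{prop:web}
Let $U\subset M$ be open and connected. Let $\varphi\colon U\to M$ be an analytic local diffeomorphism with $d(T_c\circ\varphi)\wedge dT_c=0$ for all curves $c$. Then $\varphi$ is the restriction of an element of $A$.
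\end{prop}
\begin{proof}
\emph{Step 1.} We show that $T_a\circ\varphi=\eps_aT_a$ for some sign $\eps_a$, where $a$ is any curve if $g=0$ and any non-separating curve if $g\geq2$.

Choose $b$ meeting $a$ twice in the first case and once in the second. Put $\nu=\beta_a$, respectively $\nu=\beta_a/2$. The images $b_j$ of $b$ under powers of the Dehn twist along $a$ satisfy
\[
T_{b_j}=P+Q\cos(\sigma+j\nu),
\]
where $P,Q$ are invariant under $\Phi_a$ and $\sigma\circ\Phi_a^\theta=\sigma+\theta$. The Fricke relations give $P$ and $Q$ in terms of $t=T_a$, see \cite{G97}.

If $g\geq2$, then $P=0$ and $Q^2=4(T_{[a,b]}+2-t^2)/(4-t^2)$, which is not constant by Lemma~\ref{lem:indep}. If $g=0$, the curves $a,b$ fill a four-holed sphere, with boundary traces $t_1,t_2$ on one side of $a$ and $t_3,t_4$ on the other. Then
\[
P=\frac{2(t_2t_3+t_1t_4)-t(t_1t_3+t_2t_4)}{4-t^2},\qquad Q^2=\frac{4E_{12}E_{34}}{(4-t^2)^2},
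\]
where $E_{ij}=t^2+t_i^2+t_j^2-tt_it_j-4$. Since $n\geq5$, we may assume that $t_4$ is not peripheral, so it is an independent variable. If $P$ were constant, then $t_1$ and $t_2$ would both vanish identically, which is excluded. If $P\pm Q$ were constant, then $4E_{12}E_{34}$ would be the square of a polynomial. But it is quadratic in $t_4$ with nonzero discriminant.

So for a dense set of $x\in U$, the following hold at both $x$ and $\varphi(x)$: $\nu/\pi$ is irrational, $Q$, $d\nu$ and $d(P\pm Q)$ are nonzero, and $dP\neq0$ if $g=0$. At $x$ we have $dT_{b_j}=\xi(j,\sigma+j\nu)$, where
\[
\xi(s,\theta)=dP+\cos\theta\,dQ-Q\sin\theta\,(d\sigma+s\,d\nu).
\]
If $\sin\theta=0$, this covector is nonzero and does not depend on $s$. Otherwise $\xi(0,\theta)$ and $\xi(1,\theta)$ are linearly independent, as one sees by evaluating on $X_{\beta_a}$.

Let primes denote the same objects at $\varphi(x)$, pulled back by $\varphi$. Let $H$ be the closure of $\Z(\nu,\nu')$ in $(\R/2\pi\Z)^2$. The expression $\xi(s,\theta)\wedge\xi'(s,\theta')$ is polynomial in $s$ and vanishes at $(j,\sigma+j\nu,\sigma'+j\nu')$ for all $j$. By recurrence, its coefficients vanish on the coset $(\sigma,\sigma')+H$, starting with the leading one. On this coset we therefore have $\sin\theta=0$ if and only if $\sin\theta'=0$. The surjective characters $2\theta$ and $2\theta'$ of $H$ thus have the same kernel. They are equal or opposite, so $\nu'\equiv\pm\nu\pmod\pi$.

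If $g\geq2$, this says $T_a(\varphi(x))=\pm T_a(x)$. If $g=0$, we must exclude $\nu'\equiv\pm\nu+\pi\pmod{2\pi}$. In that case $(0,\pi)\in H$. Take $(\theta,\theta')$ in the coset with $\sin\theta\neq0$. Then $2dP'=\xi'(s,\theta')+\xi'(s,\theta'+\pi)$ is a multiple of $\xi(s,\theta)$ for every $s$. Hence $dP'=0$, a contradiction. In both cases the sign is constant by analyticity.

\emph{Step 2: genus zero.} Give peripheral loops the sign $1$. Let $c$ be a curve, and choose pairs of pants on its two sides, with other boundary traces $t_1,t_3$ and $t_2,t_4$. Their union contains curves $a,b,c'$, distinct from $c$, with
\[
T_aT_b+T_c+T_{c'}=t_1t_3+t_2t_4 .
\]
Compose with $\varphi$ and subtract $\eps_a\eps_b$ times the relation. The four boundary loops are not all peripheral, so Lemma~\ref{lem:indep} gives $\eps_c=\eps_a\eps_b=\eps_1\eps_3$ provided $t_1t_3\not\equiv0$. Every curve has a side without traceless punctures. By induction on the number of punctures on that side, $\eps_c=1$. Hence $\varphi$ is the identity.

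\emph{Step 3: genus at least two.} Let $a,b$ generate the fundamental group of a handle, with base point on its boundary $c=aba^{-1}b^{-1}$. After composing $\varphi$ with an element of $A$, we have $\eps_a=\eps_b=1$. The relation $T_aT_b=T_{ab}+T_{ab^{-1}}$ then gives $\eps_{ab}=1$. So $x$ and $\varphi(x)$ have representatives that agree on $\langle a,b\rangle$. We view the images $\mathbf a,\mathbf b,\mathbf c$ as unit quaternions. For generic $x$, in the sense of Baire, $\re\mathbf a\neq0$ and $\mathbf b,\mathbf c$ have infinite order. Then $\mathbf a$ and $\mathbf c$ do not commute. Otherwise $\mathbf{bab}^{-1}=\mathbf c^{-1}\mathbf a$ would equal $\mathbf a^{-1}\neq\mathbf a$, and $\mathbf b$ would have order four.

The fundamental group of the complement of the handle is generated by simple loops $z$ that are non-separating or peripheral. Let $\mathbf z,\mathbf z'$ be the images of such a loop under the two representatives, so that $\re\mathbf z'=\pm\re\mathbf z$. Orient $z$ so that $za$ is simple. Twisting along $b$ and $c$ shows that all $zc^kab^jc^{-k}$ are simple and non-separating. By Step 1,
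\[
\re(\mathbf z'\mathbf w)=\pm\re(\mathbf z\mathbf w)\qquad\text{for }\mathbf w=\mathbf c^k\mathbf a\mathbf b^j\mathbf c^{-k}.
\]
The pairs $(\mathbf c^k,\mathbf b^j)$ are dense in a torus, so one sign $\eps$ works for all $\mathbf w$. The span of the $\mathbf w$ contains $\mathbf a$ and is invariant under conjugation by $\mathbf c$, so it has dimension at least three. Also $\re((1-\mathbf c^{-1})\mathbf w)=0$. Hence $\mathbf z'=\eps(\mathbf z+\mu(1-\mathbf c^{-1}))$ for some $\mu\in\R$.

If $\mu\neq0$, then $|\mathbf z'|=1$ gives $\re\mathbf z'=\eps\re(\mathbf z\mathbf c)$, so $\tr(zc)=\pm\tr(z)$ at $x$. This fails for generic $x$ by Lemma~\ref{lem:indep}. Indeed, $\tr(zc)+\tr(zc^{-1})=\tr(z)T_c$, and one of $zc^{\pm1}$ is a curve distinct from $z$ and $c$, because $g\geq2$ and $n\geq1$. Thus $\mathbf z'=\pm\mathbf z$, and the two representatives differ by a sign character. It is trivial on the punctures of nonzero trace, hence on all punctures. So $\varphi(x)\in Ax$ for generic $x$, and we conclude by analyticity.
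\end{proof}

\subsection{Separation property}
Consider the compact analytic manifold of triples $(x,y,\Lambda)$, where $\Lambda\colon T_xM\to T_yM$ is linear of Euclidean norm one. Each curve imposes the analytic condition $\Lambda^*dT_c(y)\wedge dT_c(x)=0$. By Noetherianity, finitely many of these conditions imply the others. We can therefore fix a finite set of curves $\Cu$ such that:
\begin{itemize}
\item it suffices to check the hypothesis of Proposition~\ref{prop:web} for $c\in\Cu$;
\item $\Cu$ contains $e_1,\dots,e_D$ with $dT_{e_1}\wedge\dots\wedge dT_{e_D}\not\equiv0$;
\item the graph on $\Cu$ whose edges join intersecting curves is connected.
\end{itemize}
We also fix an analytic embedding of $M$ in a Euclidean space on which $A$ acts by linear isometries. Balls are taken in $M$.

\begin{lem}\label{lem:sep}
There is $N$ such that, for all small $\eta>0$, every ball of radius $\eta$ contains a point $x$ with the following property. If $y\in M$ and integers $0<|k_c|,|l_c|\leq1/\eta$ satisfy
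\[
\dist\big(l_c\beta_c(y)-k_c\beta_c(x),2\pi\Z\big)\leq\eta^N\qquad\text{for all }c\in\Cu,
\]
then $\dist(y,Ax)<\eta$.
\end{lem}
\begin{proof}
We use standard properties of bounded subanalytic families \cite{DM,YC}. Let $\mathcal P_\eps$ be the compact set of $p=(u_c,v_c,w_c)_{c\in\Cu}$ with $\eps\leq|u_c|,|v_c|\leq1$ and $|w_c|\leq20$. Let $E(p,\eps,\rho)$ be the set of $x$ for which some $y$ satisfies
\[
\dist(y,Ax)\geq\eps,\qquad|v_c\beta_c(y)-u_c\beta_c(x)-w_c|\leq\rho\quad(c\in\Cu).
\]
The set $E(p,\eps,0)$ has empty interior. Otherwise we could choose $y=\varphi(x)$ analytically on an open set. Each $\beta_c\circ\varphi$ would be a nonconstant affine function of $\beta_c$. On a smaller open set, $\varphi$ would be a local diffeomorphism contradicting Proposition~\ref{prop:web}.

By compactness, there is $\rho\in(0,1]$ such that no $E(p,\eps,\rho)$ with $p\in\mathcal P_\eps$ contains a ball of radius $\eps$. The supremum of such $\rho$ is a positive subanalytic function of $\eps$. So $\rho=\eps^{N_1}$ works for some $N_1$ and all small $\eps$. Each of these sets lies within $\eps$ of its boundary, which has dimension less than $D$. Its volume is therefore $O(\eps)$, uniformly in $p$.

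Take $\eps\leq\eta$ and $\eta^N=\eps^{N_1}$. A point violating the lemma lies in $E(p,\eps,\eps^{N_1})$ for some $p=\eta(k_c,l_c,2\pi m_c)_c\in\mathcal P_\eps$ with $m_c\in\Z$. There are at most $\eta^{-N_2}$ such $p$, with $N_2$ depending only on $\Cu$. For $\eps=\eta^{N_2+D+1}$, these points have total volume $O(\eta^{D+1})$ and cannot fill the ball.
\end{proof}

\section{Mapping classes near the identity}\label{sec:calc}

Let $\|\cdot\|_r$ be the $C^r$ norm. For a diffeomorphism $\gamma$, put $\delta_\gamma(x)=\gamma(x)-x$ and $|\gamma|_r=\|\delta_\gamma\|_r$. We use the interpolation inequality $\|u\|_j\lesssim\|u\|_0^{1-j/r}\|u\|_r^{j/r}$ and, for $r\geq1$, the estimates
\begin{equation}\label{eq:tame}
\|u\circ\gamma\|_r\lesssim\|u\|_r(1+|\gamma|_1)^r+\|u\|_1(1+|\gamma|_r),\qquad|\gamma^{-1}|_r\lesssim|\gamma|_r,
\end{equation}
the second for small $|\gamma|_1$; see \cite[Appendix A]{Ho}. Let $\gamma$ be a product of any number of diffeomorphisms $\gamma_i$ with $S=\sum|\gamma_i|_1\lesssim1$. Since $\delta_{\gamma'\gamma''}=\delta_{\gamma''}+\delta_{\gamma'}\circ\gamma''$, Gronwall's lemma and \eqref{eq:tame} give
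\begin{equation}\label{eq:prod}
|\gamma|_r\lesssim\sum|\gamma_i|_r,\qquad\Big\|\delta_\gamma-\sum\delta_{\gamma_i}\Big\|_0\lesssim S^2.
\end{equation}
We also use the error bound for Euler's method. If $\|X\|_1\lesssim1$ and $\|\delta_\gamma-sX\|_0\leq s\eps$, then $\gamma^{\lfloor t/s\rfloor}$ is uniformly within $O(\eps+s)$ of the time-$t$ map of $X$, for $0\leq t\leq1$.

\begin{conv}
Here and in Section~\ref{sec:alt}, $R$ is a large integer and $K$ is a real number that is large in terms of $R$. In exponents, the constants $C$, $\kappa>0$ and those implicit in $O(\cdot)$ are \emph{independent of $R$ and $K$}. They may change from line to line, and $R$ is chosen after them. The constants in $\lesssim$ may depend on $R$ but not on $K$. Statements about families are understood with uniform constants.
\end{conv}

\begin{dfn}
A quantity is \emph{large} if its modulus is at least $K^{-C}$, and \emph{negligible} if it is $\lesssim K^{-\kappa R}$. A smooth function or vector field $f$ is \emph{moderate} if $\|f\|_r\lesssim K^{C(r+1)}$ for $0\leq r\leq\kappa R$. An element $\gamma\in\Gamma$ is \emph{tame} if $|\gamma^{\pm1}|_R\lesssim K^{CR}$. A real moderate function $f$ is \emph{available} if there are a tame $\gamma\in\Gamma$ and $s\in[K^{-CR},K^{-\kappa R}]$ such that $\delta_\gamma/s-X_f$ is negligible. We then say that $(\gamma,s)$ \emph{realizes} $f$. A complex function is available if its real and imaginary parts are.
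\end{dfn}

By interpolation, tame elements satisfy $|\gamma^{\pm1}|_r\lesssim K^{O(r)}$, and a realization satisfies
\begin{equation}\label{eq:real}
\|\delta_\gamma/s-X_f\|_r\lesssim K^{-\kappa R+O(r)}\qquad(0\leq r\leq\kappa R).
\end{equation}
Likewise, if a moderate function is negligible on a ball of large radius, then so are its derivatives of bounded order.

\begin{lem}\label{lem:calc}
The following functions are available:
\begin{enumerate}
\item a moderate function that differs negligibly from an available one;
\item $f\circ g$, for $f$ available and $g\in\Gamma$ tame;
\item a linear combination of at most $K^C$ available functions, with coefficients of modulus at most $K^C$;
\item the Poisson bracket of two available functions.
\end{enumerate}
\end{lem}
\begin{proof}
It suffices to treat real functions. Assertion (1) follows by interpolation. For (2), if $(\gamma,s)$ realizes $f$, then $g^{-1}\gamma g$ is tame by \eqref{eq:tame}. Taylor's formula for $g^{-1}$ shows that $(g^{-1}\gamma g,s)$ realizes $f\circ g$.

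For (3), let $(\gamma_i,s_i)$ realize $f_i$, with $s_i\leq K^{-\kappa R}$, and let $a_i$ be the coefficients. Put $s=K^{-\kappa R/2}$ and $\gamma=\prod\gamma_i^{\lfloor a_is/s_i\rfloor}$. The total $C^1$ size of the factors is $\lesssim sK^{O(1)}$. By \eqref{eq:prod}, $\gamma$ is tame and $\delta_\gamma/s-\sum a_iX_{f_i}$ is negligible.

For (4), we have
\[
\gamma_1\gamma_2-\gamma_2\gamma_1=(\delta_{\gamma_1}\circ\gamma_2-\delta_{\gamma_1})-(\delta_{\gamma_2}\circ\gamma_1-\delta_{\gamma_2}).
\]
By Taylor's formula and \eqref{eq:real}, this equals $s_1s_2$ times the sum of $\pm X_{\{f_1,f_2\}}$ and a negligible term. Precomposing with $(\gamma_2\gamma_1)^{-1}$ preserves this description. So the commutator or its inverse realizes $\{f_1,f_2\}$ with $s=s_1s_2$. It is tame by \eqref{eq:prod}.
\end{proof}

The next lemma lets us apply a function to a Dehn twist.

\begin{lem}\label{lem:filter}
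Let $f$ be available and $c\in\Cu$. On $M_c$, write $f=\sum_kf_k$ with $f_k\circ\Phi_c^\theta=e^{ik\theta}f_k$. There is $L\leq K^{O(1)}$ such that $\sum_{|k|>L}|kf_k|$ is negligible. For every moderate function $F$ on $\R/2\pi\Z$, the function
\[
F[\tau_c]f=\sum_{j\in\Z}\widehat F(j)\,f\circ\tau_c^j
\]
is available, and on $M_c$ it differs negligibly from $\sum_{|k|\leq L}F(k\beta_c)f_k$.
\end{lem}
\begin{proof}
Integration by parts gives $|f_k|\lesssim|k|^{-r}K^{C(r+1)}$ for $r=\lfloor\kappa R\rfloor$, so $L=K^{C+1}$ works. The coefficients $\widehat F(j)$ obey similar bounds, and the derivatives of $\tau_c^j$ grow polynomially. Hence $F[\tau_c]f$ is moderate, and the sum over $|j|>K^{C'}$ is negligible for a suitable $C'$. Lemma~\ref{lem:calc} applies to the remaining terms. Finally, \eqref{eq:twist} gives $F[\tau_c]f=\sum_kF(k\beta_c)f_k$.
\end{proof}

\section{Proof of Theorems~\ref{A} and~\ref{D}}\label{sec:alt}

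For a function $f$, put $f^A=\sum_{a\in A}f\circ a$.

\subsection{Local property}
One small mapping class produces all Hamiltonians of zero mean on some ball.

\begin{prop}\label{prop:local}
Let $\gamma\in\Gamma$ satisfy $|\gamma|_0=K^{-R}$ and $|\gamma|_R\leq K^R$, and let $|\delta_\gamma|$ be maximal at $x_*$. There is a ball $B\subset B(x_*,1/K)$ of large radius, disjoint from its images under $A\setminus\{1\}$, such that $(\dv V)^A$ is available for every moderate vector field $V$ supported in $B$.
\end{prop}
\begin{proof}
We start with $B=B(x_*,1/K)$ and shrink it a bounded number of times, keeping its radius large. Two facts allow this. A moderate function that is large at a point is large on a ball of large radius around it. A fixed nonzero analytic function on $M$ has bounded order of vanishing, so it is large somewhere in every ball of large radius.

\emph{Step 1: a first Hamiltonian.} The element $\gamma$ normalizes $A$ and is close to the identity, so it commutes with $A$. Put $s=K^{-R}$. By interpolation, $|\gamma|_r\lesssim sK^{2r}$ for $r\leq R$. The tangential part $X$ of $\delta_\gamma/s$ is thus moderate and $A$-invariant, and the normal part is negligible. Since $\gamma$ preserves the symplectic form $\omega$, the form $d\iota_X\omega$ is negligible. Hodge theory and $H^1(M;\R)=0$ give a moderate $A$-invariant function $h$ with $X-X_h$ negligible. So $h$ is available and $dh$ is large at $x_*$. All the functions built from $h$ by Lemma~\ref{lem:filter}, sums and brackets are $A$-invariant.

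Shrink $B$ so that it is disjoint from its other $A$-translates and the following are large on it: $dh$, the functions $4-T_c^2$ for $c\in\Cu$, and the brackets $\{\beta_c,\beta_{c'}\}$ for intersecting $c,c'\in\Cu$. The last condition uses Lemma~\ref{lem:indep}. We also arrange that $(\beta_{e_1},\dots,\beta_{e_D})$ is a chart on $B$ with moderate inverse.

\emph{Step 2: isolating Fourier modes.} Suppose that $f$ is available, $c\in\Cu$, and $\{\beta_c,f\}$ is large on $B$. Let $L$ be as in Lemma~\ref{lem:filter}. As $d\beta_c$ is large, there is a point in the concentric half-ball at which $\dist(m\beta_c,2\pi\Z)$ is large for all $1\leq m\leq2L$. The bracket $\{\beta_c,f\}$ is a constant multiple of $\sum kf_k$, so some $f_k$ with $0<|k|\leq L$ is large at this point. Shrink $B$ around it. We obtain a short arc $J\subset\R/2\pi\Z$, of large length, that contains $k\beta_c(B)$ in its middle half and avoids $l\beta_c(B)$ for all other $|l|\leq L$. In particular $0\notin J$.

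Let $F_0$ be a moderate cutoff supported in $J$ and equal to $1$ on its middle half, and put $a_c=F_0[\tau_c]f$. After shrinking again, $a_c$ is large on $B$. For every moderate $F$ supported in $J$,
\begin{equation}\label{eq:mode}
F[\tau_c]f-F(k\beta_c)\,a_c\quad\text{is negligible on }B.
\end{equation}
So both $a_c$ and $\beta_ca_c$ agree on $B$ with available functions, up to negligible errors. If $c'\in\Cu$ intersects $c$, then
\[
\{\beta_{c'},\beta_ca_c\}-\beta_c\{\beta_{c'},a_c\}=a_c\{\beta_{c'},\beta_c\}
\]
is large. The hypothesis of this step therefore holds for $c'$ on a smaller ball. It holds initially for $f=h$ and some $e_i$, and the graph on $\Cu$ is connected. We obtain a single ball $B$ and data $(f^c,k_c,J_c,a_c)$ satisfying \eqref{eq:mode} for every $c\in\Cu$. Let $L$ now be the largest of the thresholds used.

\emph{Step 3: isolating one ball.} Let $\eta$ be the minimum of $1/L$ and a quarter of the radius of $B$. Lemma~\ref{lem:sep} gives a point $x_0$ with $B(x_0,\eta)\subset B$. Let $I_c$ be an interval of large length centered at $\beta_c(x_0)$, such that $k_cI_c$ lies in $J_c$ and has length at most $\eta^N$. For a moderate function $G$ supported in $I_c$, define $F$ by $F(k_ct)=G(t)$ on $k_cI_c$ and by zero elsewhere. Put $g_{c,G}=F[\tau_c]f^c$. This function is available and differs negligibly from $a_cG(\beta_c)$ on $B$.

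Let $y\notin A\cdot B(x_0,\eta)$. By the choice of $x_0$, there is $c\in\Cu$ such that $l\beta_c(y)$ is at distance more than $\eta^N$ from $k_c\beta_c(x_0)$ in $\R/2\pi\Z$, for all $0<|l|\leq L$. Recall that $F(0)=0$ and that $\beta_c$ is H\"older. By Lemma~\ref{lem:filter}, $g_{c,G}$ is negligible on a ball of large radius around $y$. Consequently, an iterated bracket of boundedly many functions $g_{c,G}$, in which every $c\in\Cu$ appears, is negligible outside $A\cdot B(x_0,\eta)$.

\emph{Step 4: prescribing the bracket.} Fix $e\in\{e_1,\dots,e_D\}$. Choose a walk $c_1,\dots,c_q=e$ in the graph on $\Cu$ that visits every vertex, and put $c_{q+i}=c_i$. In this step only, we abbreviate the index $c_i$ to $i$. Given moderate functions $G_i$ supported in $I_i$, define on $B$
\[
g_i=a_iG_i(\beta_i),\qquad w_1=g_1,\qquad w_j=\{g_j,w_{j-1}\},\qquad W=w_{2q-1}X_{g_{2q}}.
\]
Then $w_{2q}=\pm\dv W$. By Step 3 and Lemma~\ref{lem:calc}, some available $A$-invariant function differs negligibly from $\dv W$ on $B$ and is negligible outside $A\cdot B$.

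Put $G(y)=G_1(y_1)\cdots G_{2q}(y_{2q})$. We have $W(x)=(\mathcal D_xG)(\beta_1(x),\dots,\beta_{2q}(x))$, where $\mathcal D_x$ is a linear differential operator of order $p=4q-3$ in $y$. Its coefficients are moderate vector fields in $x$, and its principal symbol at $\zeta\in\R^{2q}$ is
\[
\prod_{i=1}^{2q}a_i\cdot\prod_{j=2}^{2q-1}\Big\{\zeta_j\beta_j,\sum_{i<j}\zeta_i\beta_i\Big\}\cdot\zeta_{2q}X_{\beta_e}.
\]
The conclusion of the previous paragraph extends to every moderate $G$ supported in the middle half of the box $\prod I_i$. Indeed, expand $G$ in a Fourier series on the box and multiply by a product of cutoffs. Up to a negligible error, this writes $G$ as a sum of $K^{O(1)}$ moderate products.

At $\zeta=(s,-s)$ with $s\in\R^q$, the brackets in the symbol are, up to sign,
\[
s_j\sum_{i<j}s_i\{\beta_j,\beta_i\}\quad(2\leq j\leq q),\qquad s_j\sum_{j<i\leq q}s_i\{\beta_j,\beta_i\}\quad(1\leq j<q).
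\]
Each sum has a large coefficient, because consecutive curves intersect. Choose $s\in[1,2]^q$ so that all these sums are large at $x_0$. The symbol at $(s,-s)$ is then $\psi X_{\beta_e}$, where $\psi$ is moderate and large on a ball $B'\subset B$ of large radius around $x_0$. We take $B'$ so small that each $\beta_i(B')$ lies in the middle quarter of $I_i$.

Let $u$ be moderate and supported in $B'$. Using the chart $(\beta_{e_1},\dots,\beta_{e_D})$ and cutoffs in the other variables, write $u/\psi=H(\beta_1,\dots,\beta_{2q})$ on $B$, with $H$ moderate and supported in the middle half of the box. Take
\[
G(y)=\frac1{p!}\Big(\sum_{i=1}^qs_i(y_i-y_{q+i})\Big)^pH(y).
\]
The linear form in parentheses vanishes at $y=(\beta_1(x),\dots,\beta_{2q}(x))$. Only the principal symbol contributes to $\mathcal D_xG$, and $W=uX_{\beta_e}$ exactly. Hence $(\dv(uX_{\beta_e}))^A$ is available. Do this for $e=e_1,\dots,e_D$ and keep the smallest ball $B'$. Every moderate vector field supported in it is $\sum u_iX_{\beta_{e_i}}$ with moderate $u_i$.
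\end{proof}

\subsection{Propagation property}
Fix a finite Darboux atlas. After shrinking, the ball of Proposition~\ref{prop:local} is a Euclidean ball in one of its charts. We call $(\gamma,K,B)$ a \emph{stage}, and write $tB$ for the concentric ball with $t$ times the radius.

\begin{lem}\label{lem:next}
If $R$ is large and $K$ is large in terms of $R$, then every stage $(\gamma,K,B)$ has a successor $(\gamma',K',B')$ with $K'\geq K^2$ and the following property. Each point of $\frac12B$ is sent into $\frac12B'$ by an element of $\Gamma$ that is tame with respect to $K$.
\end{lem}
\begin{proof}
Let $\rho$ be the radius of $B$. Fix functions $f_1,f_2$ of zero mean, supported in the ball of radius $1/4$ in $\R^D$, that equal $p_1q_1$ and $q_1$ near the origin. Transplant them to $B$ as $\rho^2f_i(\cdot/\rho)$. They are divergences of moderate vector fields supported in $B$, so the functions $f_i^A$ are realized by pairs $(\gamma_i,s_i)$.

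The bracket $f=\{f_1,\{f_1,\dots,\{f_1,f_2\}\}\}$ with $m$ copies of $f_1$ is nonzero, and $\|X_f\|_0$ is comparable to $\rho$. By the proof of Lemma~\ref{lem:calc}, $f^A$ is realized by $(\gamma',s_1^ms_2)$, where $\gamma'$ is an iterated commutator. Define $K'$ by $|\gamma'|_0=K'^{-R}$. Then
\[
K^{\kappa m}\leq K'\leq K^{C(m+2)},\qquad|\gamma'|_R\lesssim K^{CR},
\]
where the last bound comes from \eqref{eq:prod}. These constants $C,\kappa$ do not depend on $m$. We can thus fix $m$, independently of $R$, so that $K'\geq K^2$, $|\gamma'|_R\leq K'^R$ and $1/K'\leq\rho/K$. For large $R$, the $A$-invariant function $|\delta_{\gamma'}|$ attains its maximum in $\frac14B$. Proposition~\ref{prop:local} gives a stage with $B'\subset\frac12B$, and the radius of $B'$ is at least $K^{-O(1)}$.

Let $x\in\frac12B$. Choose a Hamiltonian $f_x$ of zero mean, supported in $B$ and linear on $\frac12B$, whose time-one map takes $x$ to the center of $B'$. It can be rescaled from a bounded family of models, so $\|X_{f_x}\|_1\lesssim1$ and $f_x^A$ is realized by some $(\gamma_x,s)$. The element $\gamma_x^{\lfloor1/s\rfloor}$ is tame by \eqref{eq:prod}. By Euler's bound it takes $x$ within a negligible distance of the center of $B'$, hence into $\frac12B'$.
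\end{proof}

\subsection{Density property}
Assume that $\Gamma$ is not discrete, and fix a large $R$. There are $\gamma\in\Gamma$ with $|\gamma|_R\leq1$ and $|\gamma|_0>0$ arbitrarily small. So there is a sequence of successive stages $(\gamma_j,K_j,B_j)$, $j\geq0$. Put $U_R=\frac12B_0$.

Composing the elements of Lemma~\ref{lem:next}, we send any $x\in U_R$ into $\frac12B_j$ by some $g\in\Gamma$. Since $K_0\cdots K_{j-1}\leq K_j$, the estimate \eqref{eq:tame} shows that $g$ is tame with respect to $K_j$, uniformly in $j$ and $x$. In particular $g$ maps $B(x,K_j^{-O(1)})$ into $B_j$.

Fix a smooth vector field $V$ supported in $U_R$. A partition of unity splits it into $K_j^{O(1)}$ moderate fields $V_i$ such that $(g_i)_*V_i$ is moderate and supported in $B_j$, for tame elements $g_i$. Since $g_i$ preserves volume and normalizes $A$,
\[
f:=(\dv V)^A=\sum_i\big(\dv (g_i)_*V_i\big)^A\circ g_i.
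\]
By Proposition~\ref{prop:local} and Lemma~\ref{lem:calc}, the \emph{fixed} function $f$ is available at every stage, with uniform constants. Let $(h_j,s_j)$ realize it. By \eqref{eq:real}, $\delta_{h_j}/s_j\to X_f$ in $C^{r+1}$ for some $r=r(R)$ that tends to infinity with $R$. The powers $h_j^{\lfloor t/s_j\rfloor}$ are bounded in $C^{r+1}$ by \eqref{eq:prod}, and converge uniformly to the flow of $f$. So this flow lies in the $C^r$ closure $\overline\Gamma_r$ of $\Gamma$.

Let $\Omega_R=\Gamma A\cdot U_R$. Conjugation, a partition of unity and the Trotter product formula show that $\overline\Gamma_r$ contains the flow of $(\dv V)^A$ for every $V$ with compact support in $\Omega_R$.

The set $\Omega_R$ does not depend on $R$. Indeed, by ergodicity $\Omega_{R'}$ meets $U_R$. The flows above act transitively on $U_R$, so every point of $U_R$ is sent into the open set $\Omega_{R'}$ by an element of $\Gamma$. Hence $\Omega_R\subset\Omega_{R'}$, and equality holds by symmetry. Call this set $\Omega$. It is open and invariant, so it has full measure and contains all dense orbits. Letting $R\to\infty$, we find the flows of all $(\dv V)^A$, with $V$ compactly supported in $\Omega$, in the $C^\infty$ closure of $\Gamma$.

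A compactly supported function of zero mean on a connected open set is the divergence of a vector field compactly supported there. This proves Theorem~\ref{D}. On a Deroin--Tholozan component, the union of the finite orbits is finite \cite{BrM} and its connected complement lies in $\Omega$ \cite{BFM}. This proves the first part of Theorem~\ref{A}. If $n\geq7$, then $\Omega=M$ and the closure contains all autonomous Hamiltonian flows. These generate a dense subgroup of $\Ham(M)$. \qed

\section{Proof of Theorem~\ref{B}}\label{sec:B}

By Theorem~\ref{A}, it suffices to show that $\Gamma$ is not discrete. The idea is that many punctures share a bounded total displacement, so that most of their holonomies are almost trivial. Which ones are depends on the point of $M$, and we need a braid that exploits this at every point.

\subsection{Commutator property}
The pure braid group on $k+1$ strands acts holomorphically on tuples $z=(z_0,\dots,z_k)\in\GL(2,\C)^{k+1}$ by the Artin action. The full twist of two adjacent strands conjugates the two entries by their product. We use operator norms, and put $\|z\|=\sum\|z_i\|$.

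Define braids $W_j$ for $k=2^j$ as follows. Let $W_0$ be the full twist. A tuple with $k=2^{j+1}$ has a left half and a right half, which share the middle entry. Let $U_j$ and $V_j$ be the copies of $W_j$ acting on the two halves, and put $W_{j+1}=U_jV_jU_j^{-1}V_j^{-1}$. By induction, $W_j$ fixes every tuple with an entry equal to $1$.

Let $\K_j(\mu)$ be the compact set of tuples in $\SL(2,\C)^{2^j+1}$ whose whole pure braid orbit satisfies $\sum\|z_i-1\|\leq\mu$. We call a sequence $\eps_j\geq0$ \emph{rapid} if $\eps_j^{1/2^j}\to0$.

\begin{prop}\label{prop:comm}
For every $\mu$ there are $C$ and a rapid sequence $\eps_j$ such that $\|W_j^{\pm1}z-z\|\leq\eps_j$ whenever $\dist(z,\K_j(\mu))\leq e^{-C2^j}$.
\end{prop}

Let $E=\{x\in\SL(2,\C):\|x-1\|\leq\mu\}$. Choose $r_0\in(0,1)$ so that the closed $2r_0$-neighbourhood of $E$ consists of invertible matrices. The \emph{interior mass} of a tuple is $m(z)=\sum_{0<i<k}\|z_i-1\|$. We first treat tuples of small interior mass.

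\begin{lem}\label{lem:light}
There are $\mu_0\in(0,r_0]$ and a rapid sequence $\eps_j$ such that $\|W_j^{\pm1}z-z\|\leq\eps_j$ whenever $m(z)\leq\mu_0$ and $z_0,z_k$ are within $r_0$ of $E$.
\end{lem}
\begin{proof}
Let $Y_j$ be the set defined by these conditions with $\mu_0,r_0$ multiplied by $1+2^{-j}$. We prove for $j\geq2$ that
\begin{equation}\label{eq:light}
\|W_j^{\pm1}z-z\|\leq\frac{r_0}4\Big((3/4)^j\,b\,m(z)\Big)^{2^{j-1}}\qquad(z\in Y_j).
\end{equation}
For $j=2$, the displacement vanishes when $z_1=1$ and when $z_2=1$. So \eqref{eq:light} holds for some $b$, uniformly in $\mu_0\leq r_0/6$. Now take $\mu_0$ so small that the right side is at most $2^{-j-3}m(z)$ for all $j\geq2$ and $m(z)\leq2\mu_0$.

Assume \eqref{eq:light} for $j$, and write $U=U_j$, $V=V_j$. Let $z\in Y_{j+1}$ and $y=U^{-1}V^{-1}z$. By the choice of $\mu_0$, the halves of $z$, $V^{-1}z$ and $y$ lie in $Y_j$. Moreover $y$, $Uy$ and $Vy$ have interior mass at most $\frac32m(z)\leq r_0/2$. We have
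\begin{equation}\label{eq:commutator}
W_{j+1}z-z=\big(\delta_U(Vy)-\delta_U(y)\big)-\big(\delta_V(Uy)-\delta_V(y)\big).
\end{equation}
Let $\eps',\eps''$ be the bounds \eqref{eq:light} for the left and right halves of $y$. The left halves of $Vy$ and $y$ differ only in their last entry, by at most $\eps''$. The bound $\eps'$ stays valid when that entry ranges over the ball of radius $r_0$ around $1$. By Cauchy's estimate, the first difference in \eqref{eq:commutator} is at most $2\eps'\eps''/r_0$, and the second is similar. The interior masses of the two halves of $y$ have product at most $(\frac34m(z))^2$. This gives \eqref{eq:light} for $W_{j+1}$. Exchanging $U$ and $V$ gives it for the inverse.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:comm}]
Let $\mu_0,\eps_j$ be as in Lemma~\ref{lem:light}, and let $j$ be large. Evaluating $W_{j+1}^{\pm1}$ at $x\in\K_{j+1}(\nu)$, with $\nu\leq\mu$, takes four steps and passes through five points of $\K_{j+1}(\nu)$. There are two cases.
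\begin{enumerate}
\item[(a)] One half has interior mass at most $\mu_0/4$ at one of the five points. The braid of the other half does not change this mass, and its own braid changes it by at most $\eps_j$. So the mass is at most $\mu_0/2$ at all five points. The two factors acting on this half, which we call \emph{light}, are then $\eps_j$-close to the identity on the balls of radius $\mu_0/2$ around these points.
\item[(b)] Both halves have interior mass more than $\mu_0/4$ at all five points. Braids of one half do not move the interior of the other, so all these halves lie in $\K_j(\nu-\mu_0/4)$.
\end{enumerate}

Say that a map $F$ is \emph{$L$-controlled} at $x$, where $L\geq1$, if it is holomorphic on $B(x,1/L)$ and satisfies $\|Fz-Fx\|\leq L\|z-x\|$ there. These constants multiply under composition. Let $L_j(\nu)<\infty$ be the least constant that controls $W_j^{\pm1}$ at all points of $\K_j(\nu)$. By the Schwarz lemma, light factors are controlled by a fixed constant $L_*$. Hence
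\[
L_{j+1}(\nu)\leq\max\big(L_*^2L_j(\nu)^2,\ L_j(\nu-\mu_0/4)^4\big).
\]
Case (b) cannot occur for $\nu\leq\mu_0/4$. Induction on $\nu$, in steps of $\mu_0/4$, gives $L_j(\mu)\leq\Lambda_j:=e^{C2^j}$ for some $C>0$.

Let $s_j(\nu)$ be the supremum of $\|W_j^{\pm1}z-z\|$ on the $\Lambda_j^{-2}$-neighbourhood of $\K_j(\nu)$. We show by the same induction that it is rapid. Let $\|z-x\|\leq\Lambda_{j+1}^{-2}=\Lambda_j^{-4}$.

In case (a), the successive images of $z$ stay within $1/(4\Lambda_j)$ of those of $x$. The two factors that are not light are inverse to each other. By Cauchy's estimate, they are $2\Lambda_j$-Lipschitz on the balls of radius $1/(2\Lambda_j)$ around the five points. Deleting the light factors thus changes the result by at most $(2\Lambda_j+1)\eps_j$, and what remains is the identity. In case (b), the induction hypothesis keeps the successive images within $\Lambda_j^{-2}$ of those of $x$, and each step moves by at most $s_j(\nu-\mu_0/4)$. Therefore
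\[
s_{j+1}(\nu)\leq\max\big((2\Lambda_j+1)\eps_j,\ 4s_j(\nu-\mu_0/4)\big),
\]
which is rapid.
\end{proof}

\subsection{Boundedness property}
We now use the chain of triangles of Section~\ref{sec:chains}. Let $k\leq n-3$. Identify the hyperbolic plane with the unit disc by an orientation-reversing isometry sending $B_k$ to $0$. Lift $\phi(c_i)$ to $x_i=\exp\xi_i\in\SU(1,1)$, where $\xi_i$ generates the rotation of angle $\theta_i$.

\begin{lem}\label{lem:mass}
We have $\sum_{i=1}^{k+1}\|x_i-1\|\leq\mu(\beta_k)$, where $\mu\colon[0,2\pi)\to[0,\infty)$ is a continuous increasing function with $\mu(0)=0$ that does not depend on $n$, $k$ or $\alpha$.
\end{lem}
\begin{proof}
Suppose that a side of length $\ell$ of a hyperbolic triangle has adjacent angles $u$ and $\pi-v$. Then $u<v$, and the law of cosines gives
\[
\cosh\ell\leq\frac{1-\cos u\cos v}{\sin u\sin v},\qquad\text{that is,}\qquad e^\ell\leq\frac{\tan(v/2)}{\tan(u/2)}.
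\]
Consider the path $P(t)=x_1\cdots x_i\exp((t-i)\xi_{i+1})$, for $i\leq t\leq i+1$ and $0\leq i\leq k$. Cutting a triangle of the chain along a geodesic through its vertex $C_{i+1}$ shows that $P(t)$ is a rotation of angle $\beta(t)\leq\beta_k$ around a point of the polygonal path $B_0B_1\cdots B_k$. Let $d(t)$ be the distance from that point to $0$, and put $w=\tan(\beta_k/4)$. Applying the inequality to the remaining part of the chain gives $e^{d(t)}\tan(\beta(t)/4)\leq w$.

The first row $(a,b)$ of $P(t)$ satisfies
\[
a=\cos(\beta/2)+i\sin(\beta/2)\cosh d,\qquad|b|=\sin(\beta/2)\sinh d\leq w.
\]
So $\arg a$ stays in $[0,\pi)$ and goes from $0$ to $\beta_k/2$. The first row of $\xi_j$ is $(i\omega_j,\eta_j)$ with $|\eta_j|<\omega_j$. On the $j$th piece of the path $\dot a=i\omega_ja+b\bar\eta_j$, and hence
\[
\frac{d}{dt}\arg a\geq\omega_j\Big(1-\frac{|b|}{|a|}\Big)\geq\omega_j\Big(1-\frac w{\sqrt{1+w^2}}\Big).
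\]
Thus $\sum\|\xi_j\|\leq2\sum\omega_j\leq\beta_k(1-w/\sqrt{1+w^2})^{-1}$. Finally, $\sum\|x_j-1\|\leq\exp(\sum\|\xi_j\|)-1$.
\end{proof}

\subsection{Conclusion}\label{sec:end}
We recall the argument of Ghys \cite{Gh}. Suppose that $u^{\pm1},v^{\pm1}$ are holomorphic and $\eps$-close to the identity on the $r$-neighbourhood of a set, with $\eps\leq r/32$. By \eqref{eq:commutator} and Cauchy's estimate, their commutators are $\eps/2$-close to the identity on the $(r-8\eps)$-neighbourhood. Iterating $(u,v)\mapsto([u,v],[u,v^{-1}])$ therefore gives maps converging uniformly to the identity on the $r/2$-neighbourhood. If $u,v$ freely generate a free group, then so does every later pair, and these elements are nontrivial.

\begin{proof}[Proof of Theorem~\ref{B}]
Put $\mu=\mu(\pi+\lambda_0/2)$. Choose $j$ so that $\eps_j\leq e^{-C2^j}/32$ in Proposition~\ref{prop:comm}. Let $k=2^{j+1}$ and $n\geq\max(7,2k+2)$. Label the punctures so that $\theta_1\leq\dots\leq\theta_n$. By \eqref{eq:range}, $\beta_k\leq\pi+\lambda_0/2$ on all of $M$.

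The pure braid group on the first $k+1$ punctures embeds in $\Gamma$. It fixes $c_1\cdots c_{k+1}$ and the remaining generators. It therefore preserves the set of normalized tuples $(x_1,\dots,x_{k+1})$ coming from $M$. By Lemma~\ref{lem:mass}, this set lies in $\K_{j+1}(\mu)$, so Ghys's argument applies to $U_j,V_j$ on a complex neighbourhood of it.

These two braids do not commute. Indeed, the only relations among the full twists of adjacent strands are the commutations of disjoint ones \cite{CP}. Sending the twist of strands $i,i+1$ to the elementary matrix $1+E_{i,i+1}$ defines a homomorphism that takes $W_{j+1}$ to $1\pm E_{0,k}$. Two pure braids that do not commute generate a free group \cite{LM}. We obtain nontrivial elements of $\Gamma$ that converge to the identity on a complex neighbourhood of the normalized tuples. By Cauchy's estimates, they converge to the identity of $M$ in the $C^\infty$ topology. The action is faithful by Lemma~\ref{lem:indep}, so $\Gamma$ is not discrete, and Theorem~\ref{A} applies.

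For the second assertion, let $\lambda+\theta_1+\theta_2+\theta_3$ be small. By \eqref{eq:range} and Lemma~\ref{lem:mass}, the normalized triples are close to $(1,1,1)$. The braids $U_0,V_0$ fix this point and have identity derivative there, so Ghys's argument applies on a small ball around it.
\end{proof}

The last paragraph also shows that $\Gamma$ is not discrete in the unitary case when three peripheral classes are close to the identity.

\begin{proof}[Proof of Corollary~\ref{Cor}]
The closure in $\Ham(M)$ of a nontrivial normal subgroup of $\Gamma$ is a nontrivial normal subgroup of $\Ham(M)$, and this group is simple \cite{Ba}. For $n\geq5$, the Brunnian subgroup of $\Gamma$ is nontrivial and normal, and its nontrivial elements are all pseudo-Anosov \cite{Wh}. So pseudo-Anosov classes are dense.

Those close to the identity have small entropy, since the entropy is at most $D$ times the logarithm of the Lipschitz constant. By \eqref{eq:twist}, the product of the Dehn twists along a pants decomposition is a non-degenerate integrable twist map in the action-angle coordinates of \cite{Mar}. The KAM theorem \cite{Po}, applied to pseudo-Anosov classes close to this product, gives the invariant tori.
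\end{proof}

\end{document}
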